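\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Zl}{\Z_{(\ell)}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\begin{document}

\title[Toric manifolds with the same quantum cohomology]{Toric manifolds with the same quantum cohomology and different homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integral cohomology ring of a smooth projective toric variety does not determine its homotopy type. This answers the cohomological rigidity problem of Masuda and Suh in the negative. Rigidity fails at every prime: using Miller's theorem on the Sullivan conjecture, we construct arbitrarily many toric manifolds with the same cohomology ring, Chern classes, symplectic class and Gromov--Witten invariants that are pairwise inequivalent at each prime of a prescribed finite set. We also give an explicit pair in complex dimension four.
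\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Consider a closed connected symplectic $2n$-manifold with a Hamiltonian circle action whose fixed points are isolated. If the action is semi-free, the manifold has the cohomology ring and Chern classes of $(\PP^1)^n$ by Hattori \cite{Ha}, its equivariant cohomology by Tolman and Weitsman \cite{TW}, and its quantum cohomology by Gonzalez \cite{G1}. Behind these results lies the question of whether such invariants determine the manifold. For semi-free actions in dimension six they do \cite{TW,G2}.

The most structured setting for this question is that of \emph{toric manifolds}, by which we mean smooth complex projective toric varieties. In their study of semi-free actions, Masuda and Panov \cite{MP} proved that a Bott manifold with the cohomology ring of $(\PP^1)^n$ is diffeomorphic to it. Masuda \cite{Ma} proved that the equivariant cohomology for the full torus determines a toric manifold. Masuda and Suh \cite{MS} then posed the \emph{cohomological rigidity problem}: are two toric manifolds with isomorphic integral cohomology rings diffeomorphic, or at least homeomorphic? Its symplectic version asks whether the ring and the symplectic class determine the manifold up to symplectomorphism; see \cite{McD,PT}.

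The answer to the first problem is positive for Bott manifolds \cite{CHJ}, for Picard number two \cite{CMS}, and for many toric Fano manifolds \cite{HKM}. It is also positive for stable homotopy types at primes that are large compared with the dimension \cite{HK}. Our main theorem shows that in general rigidity fails at every prime, and that neither quantum cohomology nor the equivariant cohomology of a circle action restores it. We write $X_{(\ell)}$ for the localization of a simply connected space $X$ at a prime $\ell$.

\begin{thm}\label{main}
Let $\mathcal S$ be a finite non-empty set of primes and let $k\ge2$. There are toric manifolds $X_1,\dots,X_k$, with invariant K\"ahler forms $\om_1,\dots,\om_k$, and graded ring isomorphisms $H^*(X_1;\Z)\cong\dots\cong H^*(X_k;\Z)$ with the following properties.
\begin{itemize}
\item[a)] The isomorphisms preserve the Chern classes, the classes $[\om_j]$, and the Gromov--Witten invariants of all genera. In particular they identify the quantum cohomology rings.
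\item[b)] Each $X_j$ has a Hamiltonian circle action with isolated fixed points, and the isomorphisms lift to isomorphisms of the $H^*(BS^1;\Z)$-algebras $H^*_{S^1}(X_j;\Z)$ that preserve the equivariant Chern classes.
\item[c)] For $\ell\in\mathcal S$ and $j\ne j'$, the spaces $(X_j)_{(\ell)}$ and $(X_{j'})_{(\ell)}$ are not homotopy equivalent.
\end{itemize}
\end{thm}

The set $\mathcal S$ cannot be infinite. Toric manifolds are formal \cite{DGMS}, so two of them with isomorphic cohomology rings are rationally equivalent, and hence equivalent at all but finitely many primes.

The proof of Theorem \ref{main} gives no bound on the dimension. A separate, elementary argument gives a small example.

\begin{thm}\label{four}
There are two toric manifolds of complex dimension four that are not homotopy equivalent, although their integral cohomology rings are related by an isomorphism as in Theorem \ref{main}\,a).
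\end{thm}

\begin{cor}
The cohomological rigidity problem and its symplectic version both have negative answers, already in complex dimension four.
\end{cor}

Toric surfaces are rigid, and we leave dimension three open. We know of no earlier counterexample, although our knowledge of the most recent preprints on this problem is incomplete. The closest result we know is that of Goertsches, Konstantis and Zoller \cite{GKZ}, who found GKM manifolds with the same graph and different homotopy types. Those manifolds are not symplectic.

Our manifolds are projectivizations of sums of line bundles with equal Chern classes. To tell them apart we show that a certain sum of line bundles with zero Euler class has no nowhere vanishing section. We pull it back to a space $Z$ that maps onto a lens space, with classifying spaces of finite groups as fibres. There the bundle comes from a bundle downstairs whose Euler class is \emph{not} zero. Passing to $Z$ kills this class, but by Miller's theorem \cite{Mi} it cannot create a section.

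This use of Miller's theorem follows Zabrodsky \cite{Z}. Notbohm \cite{N} studied bundles over Borel constructions of toric spaces by related homotopy theory. The obstruction behind Theorem \ref{four} is a form of the mod $2$ invariant of Atiyah and Rees \cite{AR}. Ishida \cite{I} showed that no such example of rank two exists over a Bott manifold. The equality of Gromov--Witten invariants comes from a theorem of Fan \cite{F}.

In \S\ref{s:tools} we collect what we need about toric manifolds and about sections. In \S\ref{ss:lens} and \S\ref{ss:Z} we construct the lists of line bundles and the space $Z$. The manifolds are defined in \S\ref{ss:X}, where we also constrain the automorphisms of their cohomology. Theorem \ref{four} is proved in \S\ref{ss:ex}, which can be read right after \S\ref{ss:proj}. We prove Theorem \ref{main} in \S\ref{s:proof}.

\section{Toric Manifolds and Nowhere Vanishing Sections}\label{s:tools}

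The first two parts of this section fix notation and recall standard facts, for which we refer to \cite{BP,CLS}. The third introduces the homotopy invariant that will separate our manifolds.

\subsection{Equivariant Cohomology}\label{ss:eq}

Let $F$ be a toric manifold of complex dimension $n$, with algebraic torus $T$. Its fan defines a simplicial complex $\Si$. The vertices $v$ index the invariant prime divisors $D_v$, and the faces are the sets of divisors with a common point. The empty set counts as a face. Maximal faces have $n$ vertices, and a face with $n-1$ vertices lies in exactly two of them. Hence every face is an intersection of maximal faces. Blowing up $\bigcap_{v\in\rho}D_v$, for a face $\rho$ with at least two vertices, gives a toric manifold whose complex is the stellar subdivision of $\Si$ at $\rho$.

For $1\le N\le\infty$ put
$$B_N=F\times_T(\C^{N+1}\setminus0)^n .$$
For finite $N$ this is a toric manifold fibred over $(\PP^N)^n$. The space $B_\infty$ is the Borel construction of $F$, and the inclusion $B_N\subset B_\infty$ is $(2N+1)$-connected. Each $D_v$ induces a divisor in $B_N$ and a line bundle $\OO(D_v)$, whose first Chern class we call $x_v$. Then
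$$H^*(B_\infty;\Z)=\Z[x_v]/I_\Si,$$
where $I_\Si$ is generated by the monomials $\prod_{v\in\rho}x_v$ with $\rho\notin\Si$. A polynomial lies in $I_\Si$ exactly when, for every face $\tau$, it vanishes after setting $x_v=0$ for all $v\notin\tau$.

\begin{lemma}\label{l:cox}
Let $Z$ be a CW complex with line bundles $\la_v$ and sections $s_v$, indexed by the vertices of $\Si$. Assume that $\{v: s_v(z)=0\}$ is a face for every $z\in Z$. Then there is a map $\iota:Z\to B_\infty$ with $\iota^*\OO(D_v)\cong\la_v$ for all $v$.
\end{lemma}

\begin{proof}
Let $m$ be the number of vertices, and let $U\subset\C^m$ consist of the points whose set of zero coordinates is a face. The manifold $F$ is the quotient of $U$ by a free action of the kernel of $(\C^*)^m\to T$. So $B_\infty$ is homotopy equivalent to the Borel construction of $(\C^*)^m$ on $U$, and the $v$-th coordinate becomes a section of $\OO(D_v)$. The given data amount to a principal $(\C^*)^m$-bundle over $Z$ with an equivariant map to $U$. This defines $\iota$.
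\end{proof}

\begin{lemma}\label{l:full}
Let $\widehat K$ be a finite simplicial complex with vertex set $\mathcal E$. There is a toric manifold of dimension $n>|\mathcal E|$ whose complex contains $\widehat K$ as a full subcomplex.
\end{lemma}

\begin{proof}
Take $n>|\mathcal E|$ and regard $\mathcal E$ as a face of the complex of $\PP^n$. Subdivide at each subset $\rho\subset\mathcal E$ that is not in $\widehat K$, in order of decreasing size. Among the existing faces, the subdivision at $\rho$ removes exactly those containing $\rho$. So each $\rho$ is still a face when its turn comes, and the surviving subsets of $\mathcal E$ are the faces of $\widehat K$.
\end{proof}

\subsection{Projective Bundles and Quantum Cohomology}\label{ss:proj}

Let $E=L_1\oplus\dots\oplus L_r$ be a sum of line bundles over $B$, with $a_i=c_1(L_i)$. Let $\PP(E)$ be the bundle of lines in $E$, and put $t=c_1(\OO(1))$. The inclusion $\OO(-1)\subset E$ is a nowhere vanishing section of $E\otimes\OO(1)$, and
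\begin{equation}\label{eq:pb}
H^*(\PP(E);\Z)=H^*(B;\Z)[t]\Big/\prod_i(t+a_i).
\end{equation}
If $B$ is a toric manifold and the $L_i$ are algebraic, then $\PP(E)$ is a toric manifold.

If $E'$ has the same rank and Chern classes as $E$, then (\ref{eq:pb}) identifies the cohomology rings of $\PP(E)$ and $\PP(E')$. We call this the \emph{standard isomorphism}.

\begin{thm}[Fan \cite{F}]\label{t:fan}
Let $E$ and $E'$ be algebraic vector bundles of the same rank and the same total Chern class over a smooth projective variety. The standard isomorphism, with the dual identification of curve classes, identifies the Gromov--Witten invariants of $\PP(E)$ and $\PP(E')$ in all genera.
\end{thm}

\begin{cor}\label{c:same}
Let $E_1,\dots,E_k$ be sums of $r$ algebraic line bundles over a toric manifold $B$, all with the same total Chern class. Then the manifolds $\PP(E_j)$, with suitable invariant K\"ahler forms and the standard isomorphisms, satisfy Theorem \ref{main}\,a).
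\end{cor}

\begin{proof}
The total Chern class of $\PP(E_j)$ is $c(B)\,c(E_j\otimes\OO(1))$, which does not depend on $j$. If $D$ is a sufficiently ample class on $B$, then $t+D$ is ample on every $\PP(E_j)$, and so contains an invariant K\"ahler form. The rest is Theorem \ref{t:fan}.
\end{proof}

\subsection{Separated Classes}\label{ss:sep}

Fix a prime $\ell$ and an integer $r\ge2$. Let $\mathcal D\to(\PP^\infty)^r$ be the complement of the zero section in the sum of the $r$ hyperplane bundles. Localizing gives a fibration
$$S^{2r-1}_{(\ell)}\longrightarrow\mathcal D_{(\ell)}\longrightarrow K(\Zl^{\,r},2).$$
The fibre is a mapping telescope of spheres, so it has the homotopy type of a connected finite dimensional CW complex.

\begin{definition}
An $r$-tuple $(y_1,\dots,y_r)$ of classes in $H^2(Y;\Zl)$ is {\bf $\ell$-separated} if its classifying map $Y\to K(\Zl^{\,r},2)$ lifts to $\mathcal D_{(\ell)}$.
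\end{definition}

If $L_1\oplus\dots\oplus L_r$ has a nowhere vanishing section, then the tuple $(c_1(L_i))$ is $\ell$-separated. The property is preserved by pullback. When $Y$ is simply connected it holds on $Y$ if and only if it holds on $Y_{(\ell)}$, because $\mathcal D_{(\ell)}$ is $\ell$-local.

\begin{lemma}\label{l:sep}
Let $(y_1,\dots,y_r)$ be a tuple of classes on a CW complex $Y$.
\begin{itemize}
\item[a)] If it is $\ell$-separated, then $y_1\cdots y_r=0$.
\item[b)] For a unit $c\in\Zl$, it is $\ell$-separated if and only if $(cy_1,\dots,cy_r)$ is.
\item[c)] Assume that $Y$ has only even cells, finitely many in each dimension. If the tuple is $\ell$-separated on every skeleton, then it is $\ell$-separated.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) holds because the Euler class vanishes on $\mathcal D$.

For b), let $c$ be a positive integer prime to $\ell$. Raising every coordinate to the power $c$ gives a self-map of the fibration $\mathcal D\to(\PP^\infty)^r$. It covers multiplication by $c$ and has degree $c^r$ on the fibre, so it becomes an equivalence after localization. Complex conjugation handles $c=-1$. These values generate the group of units.

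For c), the even homotopy groups of $S^{2r-1}_{(\ell)}$ are finite by Serre's theorem. By induction on the cells, each skeleton has only finitely many vertical homotopy classes of lifts. An inverse sequence of finite non-empty sets has a non-empty limit. By homotopy extension, a compatible sequence of classes is realized by a lift on all of $Y$.
\end{proof}

The deep input in this paper is the following result.

\begin{thm}[Miller {\cite[Theorem A]{Mi}}]\label{t:miller}
Let $\Gamma$ be a finite group and $S$ a connected finite dimensional CW complex. The space of based maps $B\Gamma\to S$ is weakly contractible. Equivalently, the inclusion of the constant maps $S\to\mathrm{Map}(B\Gamma,S)$ is a weak equivalence.
\end{thm}

\begin{lemma}\label{l:descent}
Let $f:W\to Y$ be a map from a CW complex to a finite regular cell complex. Assume that the preimage of every closed cell is a subcomplex and is a $K(\Gamma,1)$ for some finite group $\Gamma$. If $(f^*y_1,\dots,f^*y_r)$ is $\ell$-separated, then so is $(y_1,\dots,y_r)$.
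\end{lemma}

\begin{proof}
For a subcomplex $Y'\subset Y$, let $\mathcal L(Y')$ be the space of lifts to $\mathcal D_{(\ell)}$ over $Y'$, and let $\mathcal L'(Y')$ be the space of lifts over $f^{-1}(Y')$. We show, by induction on the number of cells, that $f^*:\mathcal L(Y')\to\mathcal L'(Y')$ is a weak equivalence.

If $Y'$ is a closed cell, the fibration is trivial over it and the claim is Theorem \ref{t:miller}. Otherwise let $e$ be an open cell of maximal dimension in $Y'$. Then $Y'$ is the union of the proper subcomplexes $Y'\setminus e$ and $\bar e$, which meet in $\partial e$. Both $\mathcal L$ and $\mathcal L'$ turn this union into a homotopy pullback square, and the claim follows. In particular $\mathcal L(Y)$ is non-empty if $\mathcal L'(Y)$ is.
\end{proof}

\section{Sums of Line Bundles with Equal Chern Classes}

\subsection{Cocycles on a Lens Space}\label{ss:lens}

Fix a prime $\ell$ and put $G=\Z/\ell$. Let $K$ be a triangulation of the lens space $\La=S^{2\ell+1}/G$, with an ordered vertex set $\mathcal V$. The ordering orients the edges. A cocycle $\zeta\in Z^1(K;G)$ defines a flat line bundle $L_\zeta$ on $\La$, which is trivial when $\zeta$ is a coboundary.

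Choose a cocycle $z$ that generates $H^1(\La;G)$, and let $a\in H^2(\La;\Z/\ell)$ be the reduction of $c_1(L_z)$. Then $a^\ell\neq0$.

\begin{lemma}\label{l:lists}
There are two finite lists $P$ and $Q$ of cocycles in $Z^1(K;G)$, of equal length, such that:
\begin{itemize}
\item[a)] $P$ consists of $\ell$ copies of $z$ together with coboundaries, and $Q$ consists of coboundaries;
\item[b)] the restrictions of $P$ and $Q$ to any simplex of $K$ agree up to order.
\end{itemize}
\end{lemma}

\begin{proof}
We use the familiar fact that compatible marginals come from a signed measure; compare \cite{AB}. For $\si\subset\mathcal V$, let $\Z[G^\si]$ be the free abelian group on the functions $\si\to G$. Restriction of functions gives maps $\Z[G^\si]\to\Z[G^\tau]$ for $\tau\subset\si$.

On a non-empty simplex $\si$, the equation $\delta c=z|_\si$ has exactly $\ell$ solutions. Let $\mu_\si\in\Z[G^\si]$ be their formal sum, and let $\mu_\emptyset=\ell\in\Z[G^\emptyset]=\Z$. A solution is determined by its value at any one vertex, so $\mu_\si$ restricts to $\mu_\tau$ for every $\tau\subset\si$. Extending functions by zero, regard each $\mu_\tau$ as an element of $\Z[G^{\mathcal V}]$, and put
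$$\mu=\sum_{\rho\in K}\ \sum_{\tau\subset\rho}(-1)^{|\rho\setminus\tau|}\mu_\tau=\sum_c n_c[c].$$
Here the empty simplex is included in both sums on the left.

Restrict $\mu$ to a simplex $\si$. This replaces $\mu_\tau$ by $\mu_{\tau\cap\si}$. If $\rho$ has a vertex outside $\si$, the inner sum cancels in pairs. The terms with $\rho\subset\si$ add up to $\mu_\si$ by inclusion--exclusion. Applying $\delta$, we obtain the formal identity
$$\sum_c n_c\,[\delta c|_\si]=\ell\,[z|_\si].$$
Let $Q$ contain $n_c$ copies of $\delta c$ for each $c$ with $n_c>0$. Let $P$ contain $\ell$ copies of $z$, and $-n_c$ copies of $\delta c$ for each $c$ with $n_c<0$. The identity gives b), and also the equality of the lengths.
\end{proof}

Appending the same number of zero cocycles to $P$ and $Q$ preserves both properties.

\subsection{A Complex of Finite Groups}\label{ss:Z}

For a cocycle $\zeta$ and an edge $e$, let $\tilde\zeta(e)\in\{0,\dots,\ell-1\}$ be the integer that represents $\zeta(e)$. We next replace $\La$ by a space on which all the $L_\zeta$ are built from line bundles attached to the edges.

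\begin{prop}\label{p:Z}
There are a CW complex $Z$, a map $\varpi:Z\to\La$, and a line bundle $\la_e$ on $Z$ with a section $s_e$ for each edge $e$ of $K$, such that:
\begin{itemize}
\item[a)] the preimage of each closed simplex is a subcomplex, and is a $K(\Gamma,1)$ with $\Gamma$ finite;
\item[b)] over the interior of a simplex $\si$, the section $s_e$ can vanish only if $e\subset\si$;
\item[c)] $\bigotimes_e\la_e^{\otimes\tilde\zeta(e)}\cong\varpi^*L_\zeta$ for every $\zeta\in Z^1(K;G)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $i(\si)$ be the first vertex of $\si$. Define a category $\mathcal C$ whose objects are the non-empty simplices. There are morphisms $\tau\to\si$ only when $\tau\subset\si$, and then they are the simplicial chains
$$g\in C_1(\si;G)\qquad\text{with}\qquad\partial g=i(\si)-i(\tau).$$
Such chains exist. Composition is addition. Let $Z$ be the classifying space of $\mathcal C$. The obvious functor to the poset of non-empty simplices induces a map $\varpi$ to the barycentric subdivision of $K$.

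a) The preimage of a closed simplex $\si$ is the classifying space of the full subcategory $\mathcal C_\si$ on the faces of $\si$. The endomorphisms of $\si$ form the finite group $\Gamma=Z_1(\si;G)$. Choose morphisms $g_\tau:\tau\to\si$ with $g_\si=0$. Sending $g:\tau\to\tau'$ to $g+g_{\tau'}-g_\tau$ defines a retraction $\mathcal C_\si\to\Gamma$. The $g_\tau$ form a natural transformation from the identity to this retraction. Hence $B\mathcal C_\si\simeq B\Gamma$.

b) The coefficient of $e$ in $g$ defines a functor $\mathcal C\to G$, and hence a flat line bundle $\la_e$ on $Z$. This functor is zero on the full subcategory of simplices that do not contain $e$. So $\la_e$ has a nowhere vanishing section on the corresponding subcomplex of $Z$. Let $s_e$ be any continuous extension of it.

c) The left side is defined by the functor $g\mapsto\langle\zeta,g\rangle$. Let $g:\tau\to\si$, and write $\zeta|_\si=\delta c$. Then $\langle\zeta,g\rangle=c(i(\si))-c(i(\tau))$, which depends only on $\tau$ and $\si$. These values form the pullback of $\zeta$ to the barycentric subdivision under the map $\si\mapsto i(\si)$. That map is a simplicial approximation of the identity, so the resulting line bundle on $\La$ is $L_\zeta$.
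\end{proof}

\subsection{The Manifolds and Their Cohomology}\label{ss:X}

Now fix $\mathcal S$ and $k$. For $\ell\in\mathcal S$, write $K_\ell$, $P_\ell$ and $Q_\ell$ for the objects of \S\ref{ss:lens}. Take disjoint copies $K_{\ell,1},\dots,K_{\ell,k}$ of each $K_\ell$, and let $\mathcal E$ be the set of all their edges. Let $\widehat K$ be the complex with vertex set $\mathcal E$ whose faces are the sets of edges lying in a common simplex.

By Lemma \ref{l:full}, $\widehat K$ is a full subcomplex of the complex $\Si_0$ of a toric manifold of dimension $n>|\mathcal E|$. Blow up all the fixed points of that manifold. Call the result $F$ and its complex $\Si$. There is one \emph{new} vertex $v_\si$ for each maximal face $\si$ of $\Si_0$, and its neighbours are the vertices of $\si$. The other vertices are \emph{old}. Each maximal face of $\Si$ contains one $v_\si$ and lies in $\si\cup\{v_\si\}$. The faces of $\widehat K$ have fewer than $n$ vertices, so they are still faces of $\Si$.

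Choose $r>n+1$ with $r\ge4$, and greater than twice the length of every list $P_\ell$. Append zeros to all the lists to make their length $r$. We define integers $a^j_i(v)$ for $1\le j\le k$, $1\le i\le r$ and every vertex $v$ of $\Si$.

\begin{itemize}
\item[(i)] If $v$ is an edge $e$ of $K_{\ell,j'}$, put $a^j_i(v)=\tilde\zeta(e)$. Here $\zeta$ is the $i$-th term of $P_\ell$ when $j'=j$, and the $i$-th term of $Q_\ell$ when $j'\ne j$.
\item[(ii)] At the remaining old vertices, put $a^j_i(v)=0$.
\item[(iii)] Let $\si$ be a maximal face of $\Si_0$. By fullness, $\si\cap\mathcal E$ is a face of $\widehat K$. So by Lemma \ref{l:lists} there are permutations $\kappa_j$ of $\{1,\dots,r\}$ such that the restriction of $a^j_{\kappa_j(i)}$ to $\si$ does not depend on $j$. Put $a^j_{\kappa_j(i)}(v_\si)=i$ for $i<r$, and $a^j_{\kappa_j(r)}(v_\si)=M_\si$. The $M_\si$ are integers greater than $r$, different for different $\si$.
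\end{itemize}

The following is immediate from the construction.

\begin{lemma}\label{l:faces}
On each face of $\Si$, the list of functions $a^j_1,\dots,a^j_r$ is independent of $j$ up to order. On each maximal face these $r$ functions are distinct.
\end{lemma}

Let $B_N$ be the spaces associated with $F$ in \S\ref{ss:eq}. Define
$$E_j=\bigoplus_{i=1}^r\OO\Big(\sum_v a^j_i(v)D_v\Big),\qquad X^N_j=\PP(E_j)\longrightarrow B_N .$$
We also write $a^j_i$ for the linear form $\sum_v a^j_i(v)x_v$. By Lemma \ref{l:faces}, the polynomial
$$\Phi=\prod_{i=1}^r(t+a^j_i)$$
is independent of $j$ modulo $I_\Si$. So the $E_j$ have the same Chern classes, and
$$H^*(X^\infty_j;\Z)=\Z[x_v,t]/I,\qquad I=(I_\Si,\Phi),$$
for all $j$. The cohomology ring of $X^N_j$ agrees with this one in degrees at most $2N$.

The values at the new vertices were chosen to make the next statement true.

\begin{prop}\label{p:aut}
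Let $\phi$ be an invertible linear substitution of $\Q[x_v,t]$ that preserves $I\otimes\Q$ in polynomial degrees at most $r$. Then there is $c\in\Q^\times$ with $\phi(t)=ct$ and $\phi(a^j_i)=c\,a^j_i$ for all $i$ and $j$.
\end{prop}

\begin{proof}
Write $\phi(f)=f\circ g$, where $g$ is a linear automorphism of the space with coordinates $x_v,t$. For a face $\tau$, let $\Pi_\tau$ be the subspace on which $x_v=0$ for all $v\notin\tau$.

Minimal non-faces of $\Si$ have at most $n+1<r$ vertices. So the elements of $I$ of degree less than $r$ generate the same ideal as $I_\Si$, and their zero set is $\bigcup_\tau\Pi_\tau$. Thus $g$ permutes the maximal $\Pi_\tau$. It then permutes their intersections, which are all the $\Pi_\tau$. In particular it preserves the $t$-axis $\Pi_\emptyset$, and it permutes the planes $\Pi_v$ by an automorphism $\pi$ of $\Si$. This means that
$$\phi(t)=ct+\sum_v d_vx_v,\qquad\phi(x_{\pi(v)})=c_vx_v,\qquad c,\ c_v\ne0 .$$

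Let $A(v)$ be the multiset $\{a^j_1(v),\dots,a^j_r(v)\}$, which does not depend on $j$. Since $\phi(\Phi)$ lies in $I\otimes\Q$ and has degree $r$, its restriction to $\Pi_v$ is a multiple of that of $\Phi$. Comparing linear factors, we see that the affine map
$$h_v(s)=(c_vs+d_v)/c$$
carries $A(\pi(v))$ to $A(v)$.

At an old vertex, $A(v)$ consists of non-negative integers and more than half of them are $0$. At a new vertex its elements are distinct. So $\pi$ permutes the new vertices. The successive gaps of $A(v_\si)$ are $1,\dots,1,M_\si-r+1$, with at least two gaps equal to $1$ and the last one larger. An affine map rescales this sequence and possibly reverses it. It follows that $\pi(v_\si)=v_\si$ and that $h_{v_\si}$ is the identity.

Hence $\pi$ preserves the set $\si$ of neighbours of each $v_\si$. Every old vertex is an intersection of such sets, so $\pi$ is the identity.

Finally let $v$ be old. The map $h_v$ preserves $A(v)$, so it fixes the value $0$, and $d_v=0$. If $A(v)$ has a non-zero element, then $h_v$ is a scaling that preserves a non-empty finite set of positive numbers, and $c_v=c$. We have shown that $d_v=0$ for all $v$, and that $c_v=c$ whenever some $a^j_i(v)$ is non-zero. This proves the proposition.
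\end{proof}

\subsection{Example}\label{ss:ex}

Here we prove Theorem \ref{four}. The notation is independent of \S\ref{ss:lens}--\S\ref{ss:X}.

Let $B$ be the toric threefold with rays
\begin{gather*}
v_1=(1,0,0),\quad v_2=(1,1,0),\quad v_3=(0,1,0),\quad v_4=(-1,-3,0),\\
v_5=(0,-1,0),\quad v_6=(0,0,1),\quad v_7=(0,-1,-1),
\end{gather*}
whose complex is the suspension of the pentagon $12345$ with poles $6$ and $7$. It is a bundle of smooth toric surfaces over $\PP^1$, and so is smooth and projective. Put $w=D_2$, $x=D_4$, $s=D_5$ and $u=D_6$. The linear relations give $D_1=x-w$, $D_3=s+3x+u-w$ and $D_7=u$. The six non-edges give the relations
\begin{equation}\label{eq:rel}
x^2=u^2=xw=sw=0,\qquad s^2=-3xs-su,\qquad w^2=wu-xs-xu .
\end{equation}
So $xs,su,xu,wu$ is a basis of $H^4(B;\Z)$. The non-zero cubic monomials are
$$xsu=1,\quad s^2x=-1,\quad s^2u=-3,\quad s^3=6,\quad w^2u=w^3=-1 .$$
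From $c_1=\sum D_i$ and $p_1=\sum D_i^2$ we get
$$c_1(B)=2s+5x+3u-w,\qquad p_1(B)=3w^2+6xu-2wu .$$

Consider the classes
$$p=3s+6x+4u-6w,\qquad q=-3s+3x+u-3w,$$
and their sum $d=9x+5u-9w$. By (\ref{eq:rel}),
$$pq=-9(s^2+xs+su)+18(w^2+xu-wu)=18xs-18xs=0 .$$
Write $L_y$ for the line bundle with first Chern class $y$. The bundles $L_p\oplus L_q$ and $\OO\oplus L_d$ have the same Chern classes. So by Corollary \ref{c:same} the toric fourfolds
$$X=\PP(L_p\oplus L_q),\qquad X'=\PP(\OO\oplus L_d)$$
satisfy Theorem \ref{main}\,a). Their common cohomology ring is $R=H^*(B;\Z)[t]/(t(t+d))$.

\begin{lemma}\label{l:rokhlin}
The bundle $L_p\oplus L_{-q}$ has no nowhere vanishing section.
\end{lemma}

\begin{proof}
Suppose that $(s_1,s_2)$ is one. After a small perturbation, the zero set of $s_1$ is a closed oriented $4$-manifold $Y$ with normal bundle $L_p$. On $Y$ the section $s_2$ trivializes $L_{-q}$. Since $c_1(B)\equiv p+q\pmod 2$, we have $w_2(Y)\equiv q|_Y=0$. So $Y$ is spin, and its signature is divisible by $16$ by Rokhlin's theorem. On the other hand, the numbers above give $p^3=-108$ and $p_1(B)\,p=12$. Hence the signature of $Y$ is
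$$\tfrac13\big(p_1(B)-p^2\big)\,p=40,$$
which is a contradiction.
\end{proof}

\begin{lemma}\label{l:aut4}
Every graded automorphism $\phi$ of $R$ maps the set $\{t,t+d\}$ to itself or to $\{-t,-t-d\}$.
\end{lemma}

\begin{proof}
The quadratic relations of $R$ are spanned by the six in (\ref{eq:rel}) and $t(t+d)$. Regard them as quadratic forms on the space with coordinates $x,w,s,u,t$. On the $t$-axis their differentials span a space of dimension at most one. At every other point two of them have independent differentials:
\begin{itemize}
\item if $x\ne0$, take $x^2$ and $xw$;
\item if $x=0$ and $w\neq0$, take $xw$ and $sw$;
\item if $x=w=0$ and $s\ne0$, take $sw$ and $s(s+3x+u)$;
\item if $x=w=s=0$ and $u\neq0$, take $u^2$ and $s(s+3x+u)$.
\end{itemize}
So $\phi$ preserves the annihilator $H^2(B;\Z)$ of the $t$-axis. After composing with $-1$ in degree two if necessary, we have $\phi(t)=t+y$ and $\phi(t+d)=t+y'$ with $y,y'\in H^2(B;\Z)$. The relation $(t+y)(t+y')=0$ gives $y+y'=d$ and $yy'=0$. Hence $\phi(d)=y'-y$ has square $d^2$.

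Write $\phi(d)=\alpha s+\beta x+\gamma u+\delta w$. Comparing the coefficients of $wu$, $xu$, $su$ and $xs$, we get
\begin{gather*}
(\gamma+\delta)^2=\gamma^2-9,\qquad 2\beta\gamma=\delta^2+9,\\
\alpha(2\gamma-\alpha)=0,\qquad 2\alpha\beta-3\alpha^2-\delta^2=-81 .
\end{gather*}
Up to an overall sign, the first two equations force $(\beta,\gamma,\delta)$ to be $(9,5,-9)$, $(1,5,-1)$ or $(3,3,-3)$. The last two then leave only $\pm d$ and $\pm3(2s+x+u-w)$. Since $d$ is primitive, $\phi(d)=\pm d$. Thus $\{y,y'\}=\{0,d\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
On $X'$ the bundle $L_t\oplus L_{t+d}$ has a nowhere vanishing section. Suppose that $X\to X'$ is a homotopy equivalence. Pull the section back and apply Lemma \ref{l:aut4}, conjugating if necessary. We find that $L_t\oplus L_{t+d}$ has a nowhere vanishing section on $X$ as well. The summand $L_q$ defines a section $B\to X$ along which $t$ restricts to $-q$. So $L_{-q}\oplus L_p$ has a nowhere vanishing section on $B$, contrary to Lemma \ref{l:rokhlin}.
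\end{proof}

\section{Proof of main result}\label{s:proof}

We return to the notation of \S\ref{ss:X}. The manifolds of Theorem \ref{main} will be $X_j=X^N_j$ for one sufficiently large $N$. The tuple $(t+a^j_1,\dots,t+a^j_r)$ is $\ell$-separated on $X^N_j$, since $E_j\otimes\OO(1)$ has a nowhere vanishing section there. The same tuple makes sense on $X^N_{j'}$, where its product is still zero. The key point is the next lemma.

\begin{lemma}\label{l:main}
Let $\ell\in\mathcal S$ and $j\ne j'$. For all sufficiently large $N$, the tuple $(t+a^j_1,\dots,t+a^j_r)$ is not $\ell$-separated on $X^N_{j'}$.
\end{lemma}

\begin{proof}
Suppose that it is $\ell$-separated for infinitely many $N$. The space $X^\infty_{j'}$ is simply connected, and its homology is free, even and of finite type. So it has the homotopy type of a CW complex with only even cells, finitely many in each dimension. The inclusion of the $2N$-skeleton factors through $X^N_{j'}$ up to homotopy. By Lemma \ref{l:sep}\,c), the tuple is $\ell$-separated on $X^\infty_{j'}$.

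Apply Proposition \ref{p:Z} to the copy $K_{\ell,j}$. We obtain $\varpi:Z\to\La$, and a pair $(\la_e,s_e)$ for each vertex $e$ of $\Si$ that is an edge of $K_{\ell,j}$. To every other vertex of $\Si$ assign the trivial bundle with the section $1$. By Proposition \ref{p:Z}\,b), the sections that vanish at a given point are indexed by edges of a single simplex. These form a face of $\widehat K\subset\Si$. So Lemma \ref{l:cox} gives a map $\iota:Z\to B_\infty$.

By Proposition \ref{p:Z}\,c) and rule (i), the summands of $\iota^*E_{j'}$ are the bundles $\varpi^*L_\zeta$ with $\zeta$ in $Q_\ell$. They are all trivial. The summands of $\iota^*E_j$ are the $\varpi^*L_\zeta$ with $\zeta$ in $P_\ell$. So $\ell$ of them are $\varpi^*L_z$, and the others are trivial.

The trivialization of $\iota^*E_{j'}$ gives a map
$$Z\times\PP^{r-1}\longrightarrow X^\infty_{j'}$$
covering $\iota$, which pulls $t$ back to the hyperplane class $h$. Under this map our tuple becomes, up to order, the pullback by $\varpi\times\mathrm{id}$ of the tuple
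\begin{equation}\label{eq:tuple}
\big(\underbrace{h+c_1(L_z),\dots,h+c_1(L_z)}_{\ell},\ \underbrace{h,\dots,h}_{r-\ell}\big)
\end{equation}
on $\La\times\PP^{r-1}$. Hence that pullback is $\ell$-separated.

Triangulate $\PP^{r-1}$ and give $\La\times\PP^{r-1}$ the product cell structure. By Proposition \ref{p:Z}\,a), the map $\varpi\times\mathrm{id}$ satisfies the hypothesis of Lemma \ref{l:descent}. So (\ref{eq:tuple}) is $\ell$-separated, and its product vanishes by Lemma \ref{l:sep}\,a). But modulo $\ell$ this product is
$$(h+a)^\ell h^{r-\ell}=h^r+a^\ell h^{r-\ell}=a^\ell h^{r-\ell},$$
which is not zero in $H^{2r}(\La\times\PP^{r-1};\Z/\ell)$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $N\ge r$ so large that Lemma \ref{l:main} holds for all of the finitely many triples $(\ell,j,j')$. Put $X_j=X^N_j$, and use the standard isomorphisms. Part a) is Corollary \ref{c:same}.

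For b), let $\mathbb T$ be the compact torus of the toric manifold $B_N$. The bundles $\OO(D_v)$ have canonical $\mathbb T$-linearizations, so $\mathbb T$ acts on $E_j$ and, preserving $\om_j$, on $X_j$. The action is Hamiltonian because $X_j$ is simply connected. The equivariant classes of the $D_v$ satisfy the relations in $I_\Si$, since the divisors indexed by a non-face have no common point. Hence the $E_j$ have the same equivariant Chern classes.

The divisors $D_v$ through a fixed point of $B_N$ are indexed by a maximal face $\tau$ of $\Si$. At that point the weights of the $\OO(D_v)$ with $v\in\tau$ are linearly independent, and the other $\OO(D_v)$ have weight zero. By Lemma \ref{l:faces}, the $r$ weights of $E_j$ there are distinct. So $\mathbb T$ has isolated fixed points on every $X_j$, and a generic circle in $\mathbb T$ has the same fixed points. The equivariant forms of (\ref{eq:pb}) and of the identity $c(X_j)=c(B_N)\,c(E_j\otimes\OO(1))$ now give b).

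For c), suppose that $f:(X_{j'})_{(\ell)}\to(X_j)_{(\ell)}$ is a homotopy equivalence. In degree two, $f^*$ is an invertible linear substitution in $x_v,t$ with coefficients in $\Zl$. Since $N\ge r$, it preserves $I\otimes\Q$ in polynomial degrees at most $r$. By Proposition \ref{p:aut},
$$f^*t=ct,\qquad f^*(t+a^j_i)=c\,(t+a^j_i)\quad(1\le i\le r).$$
The scalar $c$ is a unit of $\Zl$, because $f^*$ is invertible over $\Zl$. The tuple $(t+a^j_i)_i$ is $\ell$-separated on $X_j$, so its pullback $(c\,(t+a^j_i))_i$ is $\ell$-separated on $X_{j'}$. By Lemma \ref{l:sep}\,b), so is $(t+a^j_i)_i$. This contradicts Lemma \ref{l:main}.
\end{proof}

\end{document}
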